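\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{THEOREM}[section]
\newtheorem{proposition}[theorem]{PROPOSITION}
\newtheorem{corollary}[theorem]{COROLLARY}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{REMARK}
\newtheorem{remarks}[theorem]{REMARKS}

\def\grade{\operatorname{grade}}
\def\depth{\operatorname{depth}}
\def\pd{\operatorname{pd}}
\def\Supp{\operatorname{Supp}}
\def\Spec{\operatorname{Spec}}
\def\Ann{\operatorname{Ann}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\Tor{\operatorname{Tor}}
\def\Ker{\operatorname{Ker}}
\def\mm{\mathfrak m}
\def\pp{\mathfrak p}
\def\qq{\mathfrak q}
\def\xx{\mathbf x}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cK{\mathcal K}
\def\cC{\mathcal C}
\def\cP{\mathcal P}
\def\cO{\mathcal O}
\let\phi=\varphi

\title{Koszul complexes and the dimension conjectures\\ of Peskine and Szpiro}
\author{Claude}
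\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We disprove the dimension inequality, the strong intersection conjecture
and the grade conjecture for modules of finite projective dimension. All
three fail over every field, and already for cyclic modules of projective
dimension three. The examples come from a criterion for a module to be a
quotient of a module of finite projective dimension by a submodule with
small support. We determine all possible values of $\grade M$, $\dim M$ and
$\dim R$, and the exact form of the dimension inequality over complete
intersections containing a field. We also show that Serre's vanishing and
positivity statements fail for pairs of modules which both have finite
projective dimension.
\end{abstract}

\section{Introduction}

Consider the following question. Let
$0\to F_p\to\dots\to F_1\overset{\phi}{\to}F_0$ be a finite free resolution
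of a module $M\neq0$ over a noetherian local ring $R$, and let $I_\phi$ be
the ideal of minors of $\phi$ of size $\operatorname{rank}F_0$. How far does
the number $\grade I_\phi=\grade M$ control the codimension of $I_\phi$, in
$R$ and in the residue class rings of $R$?

For a single matrix there is Macaulay's bound. For a complex
$R^m\overset{\chi}{\to}R^n\overset{\lambda}{\to}R^l$ with $m,l\le n$, Ichim
and Vetter proved in [IV], Corollary 6.2, that two proper ideals $I_\chi$,
$I_\lambda$ of maximal minors can both have grade greater than $|n-m-l|+1$
only if both grades equal $n-m-l+2$. Such bounds persist under every change
of rings. For resolutions of arbitrary length the expected answer is
contained in three conjectures from the work of Peskine and Szpiro ([PS1],
[PS2]). Let $N\ne0$ be a finitely generated module such that $M\otimes N$
has finite length.
\begin{enumerate}
\item[(DI)] {\it Dimension inequality:} $\dim M+\dim N\le\dim R$.
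\item[(SI)] {\it Strong intersection conjecture:} $\dim N\le\grade M$.
\item[(GC)] {\it Grade conjecture:} $\grade M+\dim M=\dim R$.
\end{enumerate}
They hold over regular rings [S], for graded modules [PS2], and if
$\grade M\le1$. Hochster proved (DI) for hypersurfaces in unramified regular
rings [H], and (GC) is clear over Cohen-Macaulay rings. The weaker inequality
$\dim N\le\pd M$ is the intersection theorem of Peskine, Szpiro and Roberts
([PS1], [R2]). See [R3] for a survey. We know of no earlier counterexample
to any of the three conjectures.

We show that all of them are false, and we determine what remains true. As
soon as $\grade M\ge2$, the intersection theorem cannot be improved: for all
$2\le g<p$ there is an example with $\grade M=g$ and $\dim N=\pd M=p$ over a
Cohen-Macaulay ring of dimension $p$ (Theorem \ref{SI}). The difference
$\dim R-\grade M-\dim M$ takes every value from $0$ to $\dim M$, and no other
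(Theorem \ref{GC}). Over complete intersections of codimension $c\ge1$
containing a field, the best bound for $\dim M+\dim N$ is $\dim R+c-1$
(Theorem \ref{CI}). The smallest examples live on the rings
$$
k[u_1,u_2,v_1,v_2,w_1,\dots,w_t]/(u_1v_2-u_2v_1,\ u_iw_j),
$$
localized at the origin, with $t=1$ for (DI) and (SI) and $t=2$ for (GC).

It does not help to require that $N$ has finite projective dimension, too.
For such pairs the dimension inequality, the positivity of Serre's
intersection multiplicity and its vanishing all fail (Theorems \ref{PAIRS}
and \ref{VANISHING}).

All examples rest on Theorem \ref{MAIN}. A special case reads as follows. If
$R$ is Cohen-Macaulay with an isolated singularity, then every proper
hypersurface section of an irreducible closed set $\Gamma\subset\Spec R$ is
the support of a module of finite projective dimension. Passing to the
section lowers the dimension only by one, whereas $\Gamma$ may violate the
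dimension inequality by much more.

The closest earlier work concerns modules of finite length. Dutta, Hochster
and McLaughlin [DHM] found such a module of finite projective dimension with
a negative intersection multiplicity. Levine [L] and Roberts and Srinivas
[RS] obtained modules of this kind from localization sequences in
$K$-theory. From them we take the idea of extending a perfect complex across
the closed point, in the form given by Thomason and Trobaugh [TT]. Shortening
a complex by cones over Koszul complexes is a device of Foxby (see [FH] and
[RS]). For supports of positive dimension this device is obstructed by
cohomology on the punctured spectrum. We avoid the obstruction by extending a
high syzygy of the module instead of the module itself.

\section{Preliminaries}

Throughout, $(R,\mm)$ is a noetherian local ring, and modules are finitely
generated. For $M\ne0$ one has
$\grade M=\min\{\depth R_\qq:\qq\in\Supp M\}$, and
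\begin{equation}\label{basic}
\depth R\le\grade M+\dim M\le\dim R .
\end{equation}
In particular (SI) implies (DI).

Complexes are indexed cohomologically, and morphisms of complexes are taken
in the derived category. A perfect complex $\cF$ has {\it amplitude in
$[a,b]$} if it is isomorphic to a complex of finite free modules which vanish
outside the degrees $a,\dots,b$. If in addition $H^b(\cF)=0$, then the last
map is split surjective, so the amplitude is in $[a,b-1]$. We write $\cF^*$
for the dual complex. For a noetherian scheme $U$, the Grothendieck group of
perfect complexes is denoted by $K_0(U)$.

The next theorem collects the known results on which we rely.

\begin{theorem}\label{KNOWN}
\begin{enumerate}
\item[\rm(a)] Let $U\subset\Spec R$ be open. A perfect complex on $U$ is
isomorphic to the restriction of a perfect complex over $R$ if and only if
its class in $K_0(U)$ is an integral multiple of $[\cO_U]$.
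\item[\rm(b)] Let $\xx$ be a regular sequence of length $p$, and let $\cF$
have amplitude in $[-p,0]$. If $H^j(\cF)$ is supported in $V(\xx)$ for all
$j<0$, then $H^j(\cF)=0$ for all $j<0$.
\item[\rm(c)] If $M,N\neq0$ and $M\otimes N$ has finite length, then
$\dim N\le\pd M$.
\item[\rm(d)] Let $\pd M<\infty$. If $\grade M=0$, then $\Supp M=\Spec R$.
If $\grade M=1$, then $\Supp M\supset V(a)$ for some regular element
$a\in\mm$.
\end{enumerate}
\end{theorem}

Part (a) is [TT], 5.2.2, together with $K_0(R)=\mathbb Z$. Part (b) is the
acyclicity lemma of [PS1], applied at a minimal prime of the support of the
cohomology in negative degrees. Part (c) is the intersection theorem. The
first half of (d) is due to Auslander and Buchsbaum, and the second to MacRae
[M]. It follows from (d) that (SI) and (GC) hold if $\grade M\le1$.

Some of our rings are obtained by attaching an affine space to a cone.

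\begin{proposition}\label{GLUE}
Let $A$ be a standard graded Cohen-Macaulay domain over a field $k$, and let
$P\ne0$ be a homogeneous ideal such that $A/P$ is a polynomial ring in $s$
variables. For $t\ge1$ let $R$ be the localization of
$$A[w_1,\dots,w_t]\big/P\cdot(w_1,\dots,w_t)$$
at its irrelevant maximal ideal. Then $R$ is reduced, $R/PR$ is regular of
dimension $s+t$, and $R_\qq$ is a localization of $A$ whenever
$\qq\not\supset P$. Moreover
$$\dim R=\max(\dim A,s+t),\qquad \depth R\ge s+1 .$$
\end{proposition}

\begin{proof}
Before localization the ring is $A\oplus(w)(A/P)[w]$. So it is the kernel of
the surjection $A\oplus(A/P)[w]\to A/P$ given by the difference of the
projections. Both summands on the left have depth at least $s+1$, and $A/P$
has depth $s$. This gives the bound for the depth. The other assertions are
immediate.
\end{proof}

\section{Koszul Complexes and Amplitude}

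In this section and the next {\it $\xx=x_1,\dots,x_p$ is a regular sequence
in $\mm$, $p\ge1$, and
$$Z=V(\xx),\qquad U=\Spec R\setminus Z .$$}
The sheaf on $U$ defined by a module $L$ is denoted by $L_U$.

Let $\cK_n$ be the Koszul complex of $x_1^n,\dots,x_p^n$, placed in the
degrees $-p,\dots,0$. It resolves $R/J_n$ where $J_n=(x_1^n,\dots,x_p^n)$, and
$\cK_n^*\cong\cK_n[-p]$. The ideal $J_n$ has finite projective dimension, and
the inclusion $J_n\to R$ is an isomorphism over $U$. The direct limit of the
complexes $\cK_n^*$ is the \v Cech complex of $\xx$. Hence for every bounded
complex $\cC$
\begin{equation}\label{limits}
\varinjlim\Hom(\cK_n,\cC[j])=H^j_Z(\cC),\qquad
\varinjlim\Hom(J_n,\cC[j])=H^j(U,\cC).
\end{equation}
The natural map $H^j_Z(\cC)\to H^j(\cC)$ is induced by $R\to\cK_n$. For a
module $L$ we have $H^j_Z(L)=0$ if $j>p$, and $H^j(U,L_U)=0$ if $j\ge p$.

\begin{proposition}\label{SHORTEN}
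Let $\cF$ have amplitude in $[a,j]$, and suppose that $H^j(U,\cF)=0$.
\begin{enumerate}
\item[\rm(a)] There is an exact triangle
$$\cK_n^{\oplus r}[-j]\to\cF\to\cF'\to\cK_n^{\oplus r}[-j+1]$$
in which $\cF'$ has amplitude in $[\min(a,j-p-1),\,j-1]$. The morphism
$\cF\to\cF'$ is an isomorphism over $U$.
\item[\rm(b)] If $\psi:\cF\to\cC$ is a morphism and $H^j_Z(\cC)=0$, then the
triangle can be chosen such that $\psi$ factors through $\cF'$.
\end{enumerate}
\end{proposition}

\begin{proof}
By assumption $H^j_Z(\cF)\to H^j(\cF)$ is surjective. We lift $r$ generators
of $H^j(\cF)$. By (\ref{limits}), for large $n$ the lifts define a morphism
$\alpha:\cK_n^{\oplus r}[-j]\to\cF$ which is surjective on $H^j$. Its cone
$\cF'$ has amplitude in $[\min(a,j-p-1),j]$, and $H^j(\cF')=0$. Since $\cK_n$
is exact over $U$, we obtain (a).

The components of $\psi\alpha$ represent elements of $H^j_Z(\cC)=0$. So
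$\psi\alpha=0$ after $n$ has been increased, and (b) follows.
\end{proof}

The point of the following statement is that the upper bound $p$ does not
depend on the module.

\begin{proposition}\label{EXTEND}
Let $\Omega$ be a module such that $\Omega_U$ is perfect and
$[\Omega_U]\in\mathbb Z[\cO_U]$. Then there are a perfect complex $\cG$ with
amplitude in $[a,p]$, for some $a$, and a morphism $\psi:\cG\to\Omega$ which
is an isomorphism over $U$.
\end{proposition}

\begin{proof}
Theorem \ref{KNOWN},(a) provides a perfect complex $\cG$ over $R$ and an
isomorphism $\cG|_U\to\Omega_U$. By (\ref{limits}) this isomorphism is an
element of
$$H^0(U,\cG^*\otimes\Omega)=\varinjlim\Hom(\cG\otimes^{\mathbf L}J_n,\Omega).$$
We replace $\cG$ by the perfect complex $\cG\otimes^{\mathbf L}J_n$ for a
large $n$, and get a morphism $\psi:\cG\to\Omega$ which is an isomorphism
over $U$.

Suppose that $\cG$ has amplitude in $[a,j]$ with $j>p$. Then
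$H^j(U,\cG)=H^j(U,\Omega_U)=0$ and $H^j_Z(\Omega)=0$. So Proposition
\ref{SHORTEN} lowers $j$ by one, and the new morphism to $\Omega$ is again an
isomorphism over $U$. We repeat this until $j=p$.
\end{proof}

\section{Modules with Prescribed Support}

We can now prove the main existence theorem.

\begin{theorem}\label{MAIN}
Let $L$ be a module which satisfies the following conditions:
\begin{enumerate}
\item[\rm(1)] $\pd L_\qq+\dim R/\qq\le p+1$ for all $\qq\in U\cap\Supp L$;
\item[\rm(2)] the class of $L_U$ in $K_0(U)$ is an integral multiple of
$[\cO_U]$.
\end{enumerate}
Then there is an exact sequence
$$0\to T\to M\to L\to0$$
with $\pd M\le p$ and $\Supp T\subset Z$.
\end{theorem}

\begin{proof}
By (1) the sheaf $L_U$ is perfect, so (2) makes sense. We first note that
\begin{equation}\label{ext}
\Ext^j_U(L_U,\cO_U)=0\qquad\text{for } j>p .
\end{equation}
Indeed, if $\qq$ lies in the support of $\mathcal Ext^i(L_U,\cO_U)$, then
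$\dim R/\qq\le p+1-i$ by (1). Since $\mm\notin U$, this support has dimension
at most $p-i$. So (\ref{ext}) follows from Grothendieck's vanishing theorem
and the local-to-global spectral sequence.

Next we construct a perfect complex in non-positive degrees which agrees with
$L$ over $U$. Put $s=p+2$. Let $\cP=(F_{s-1}\to\dots\to F_0)$ be the
beginning of a free resolution of $L$, placed in the degrees $-s+1,\dots,0$,
and let $\Omega=\Ker(F_{s-1}\to F_{s-2})$. There is an exact triangle
$$\Omega[s-1]\to\cP\to L\to\Omega[s].$$
Hence $\Omega_U$ is perfect, and $[\Omega_U]\in\mathbb Z[\cO_U]$. Choose
$\psi:\cG\to\Omega$ as in Proposition \ref{EXTEND}, and let $\cF$ be the cone
of the composition
$$\cG[s-1]\to\Omega[s-1]\to\cP .$$
The terms of $\cF$ contributed by $\cG$ lie in degrees $\le p-s=-2$. Thus
$\cF$ has amplitude in $[-j,0]$ for some $j$, and $H^0(\cF)=L$. Over $U$ the
complex $\cF$ is isomorphic to $L_U$. In particular
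\begin{enumerate}
\item[$(*)$] $H^i(\cF)$ is supported in $Z$ for $i<0$, and there is a
surjection $H^0(\cF)\to L$ whose kernel is supported in $Z$.
\end{enumerate}

We now shorten $\cF$ from the other end, keeping $(*)$. Suppose that $j>p$.
The dual $\cF^*$ has amplitude in $[0,j]$, and $H^j(U,\cF^*)=0$ by $(*)$ and
(\ref{ext}). We apply Proposition \ref{SHORTEN},(a) to $\cF^*$. Since
$j-p-1\ge0$, the new complex has amplitude in $[0,j-1]$. Its dual $\cF'$ has
amplitude in $[-j+1,0]$ and fits into an exact triangle
$$\cF'\to\cF\to(R/J_n)^{\oplus r}[j-p]\to\cF'[1].$$
The third term is supported in $Z$ and has its cohomology in degree
$p-j<0$. Therefore $H^0(\cF')\to H^0(\cF)$ is surjective, and $\cF'$ again
satisfies $(*)$.

After finitely many steps we reach a complex $\cF$ with amplitude in $[-p,0]$
which satisfies $(*)$. By Theorem \ref{KNOWN},(b) it is a free resolution of
$M=H^0(\cF)$.
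\end{proof}

\begin{remark}\label{SECTION}
Let $G$ be a module with $\pd G_\qq<\infty$ for all $\qq\in U$, and let
$f\in\mm$ be $G$-regular. Then $L=G/fG$ satisfies condition (2), because
$[L_U]=[G_U]-[G_U]=0$. This is the only way in which we shall verify (2) in
the examples.
\end{remark}

Over a Cohen-Macaulay ring the theorem becomes an equivalence. We write
$G_0(R)$ for the Grothendieck group of all modules.

\begin{corollary}\label{CM}
Let $R$ be Cohen-Macaulay of dimension $p\ge1$, so that $U$ is the punctured
spectrum.
\begin{enumerate}
\item[\rm(a)] Let $\pd L_\qq<\infty$ for all $\qq\ne\mm$. Then $L$ is a
quotient of a module of finite projective dimension by a submodule of finite
length if and only if $[L_U]\in\mathbb Z[\cO_U]$.
\item[\rm(b)] Let $U$ be regular. A non-empty closed set $W\subset\Spec R$ is
the support of a module of finite projective dimension if and only if it is
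the support of a module whose class in $G_0(R)\otimes\mathbb Q$ is a multiple
of $[R]$.
\item[\rm(c)] Let $U$ be regular. If $\Gamma\ne\emptyset$ is closed and
$f\in\mm$ vanishes on no component of $\Gamma$, then $\Gamma\cap V(f)$ is the
support of a module of finite projective dimension.
\end{enumerate}
\end{corollary}

\begin{proof}
The conditions in (a) and (b) are clearly necessary. For $\qq\in U\cap\Supp L$
we have $\pd L_\qq\le\dim R_\qq=p-\dim R/\qq$. So condition (1) of Theorem
\ref{MAIN} is automatic, and (a) follows. If $U$ is regular, then $K_0(U)$ is
the Grothendieck group of coherent sheaves on $U$. Hence in (b) a suitable
direct sum of copies of the given module satisfies the condition in (a). For
(c) use Remark \ref{SECTION}, with $G$ the reduced coordinate ring of
$\Gamma$.
\end{proof}

In an important case the module can be replaced by a cyclic one.

\begin{proposition}\label{CYCLIC}
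In the situation of Theorem \ref{MAIN} let $p\ge2$, and suppose that $L$ is
cyclic and annihilated by $x_2,\dots,x_p$. Then there is an ideal $J$ such
that $\pd R/J\le p$ and $(R/J)_U\cong L_U$.
\end{proposition}

\begin{proof}
Take $0\to T\to M\to L\to0$ as in the theorem. After replacing the $x_i$ by
powers we may assume that $x_iT=0$ for all $i$ and $x_iM=0$ for $i\ge2$. Let
$m_0\in M$ lift a generator of $L$, and put $I=(\xx)$.

Since $\xx$ is a regular sequence, $I^s$ is generated by symbols $[\mu]$,
one for each monomial $\mu$ of degree $s$ in $\xx$, subject to the relations
$$x_i[\nu x_j]=x_j[\nu x_i]\qquad(i\ne j,\ \deg\nu=s-1).$$
Choose $s$ large. Send $[x_1^s]$ to $m_0$, and the other symbols to a family
of generators of $T$. The image of $x_i[\nu x_j]$ can be non-zero only if
$i=1$ and $\nu x_j=x_1^s$, and this is impossible for $i\ne j$. So we get a
surjection $I^s\to M$. Its kernel $J$ fits into an exact sequence
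$$0\to M\to R/J\to R/I^s\to0 .$$
The module $R/I^s$ is supported in $Z$ and has projective dimension $p$.
\end{proof}

\section{Grade and Dimension}

From now on {\it $k$ is an arbitrary field, and graded $k$-algebras are
localized at the irrelevant maximal ideal whenever they serve as local
rings.} For $n\ge2$ put
$$A_n=k[u_1,\dots,u_n,v_1,\dots,v_n]/(u_iv_j-u_jv_i:\ 1\le i<j\le n).$$
This is a normal Cohen-Macaulay domain of dimension $n+1$ with an isolated
singularity (see [BV]). We denote by $R_{n,t}$ the ring obtained in
Proposition \ref{GLUE} from $A=A_n$ and $P=(u_1,\dots,u_n)$. It has dimension
$n+t$ and depth at least $n+1$.

\begin{proposition}\label{EXAMPLE}
Let $g\ge2$, $e\ge1$, $t\ge1$. Put $p=g+e$, $n=p-1$, $R=R_{n,t}$ and
$$W=V(v_1,\dots,v_n,\ w_1,\dots,w_t,\ u_{e+1},\dots,u_n).$$
Then there are a module $M$ and a closed set $Z$ of dimension $t-1$ such that
$$\pd M\le p,\qquad\grade M=g,\qquad W\subset\Supp M\subset W\cup Z .$$
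If $e=1$, then $M$ can be chosen cyclic.
\end{proposition}

\begin{proof}
Choose a regular sequence $\xx$ of length $p$, and put $Z=V(\xx)$. Then
$\dim Z=\dim R-p=t-1$. Note that $e+1\le n$. Let
$$G=R/(v,w,u_{e+2},\dots,u_n),\qquad L=G/u_{e+1}G .$$
These are regular local rings of dimensions $e+1$ and $e$, and $\Supp L=W$.

A prime $\qq\ne\mm$ in $\Supp G$ does not contain $P$. So $R_\qq$ is a
localization of $A_n$ at a non-singular point, and $\pd G_\qq<\infty$. For
$\qq\in W\setminus\{\mm\}$ the ring $L_\qq$ is a regular residue class ring of
$R_\qq$ of codimension $n+1-e=g$. Hence $\pd L_\qq+\dim R/\qq\le g+e=p$. By
Remark \ref{SECTION} we may apply Theorem \ref{MAIN}. It yields a module $M$
with $\pd M\le p$ which agrees with $L$ outside $Z$.

We have $\depth R_\qq\ge p>g$ for $\qq\in Z$, and $\depth R_\qq\ge g$ for
$\qq\in W$, with equality at the generic point of $W$. In particular this
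point is not in $Z$. So $W\subset\Supp M$ and $\grade M=g$.

If $e=1$, then $\grade L=p-1$. We can choose $x_2,\dots,x_p$ in $\Ann L$ and
use Proposition \ref{CYCLIC}.
\end{proof}

The case $t=1$ settles (DI) and (SI).

\begin{theorem}\label{SI}
Let $2\le g<p$. There are a reduced Cohen-Macaulay local $k$-algebra $R$ of
dimension $p$, a module $M$, and a regular residue class ring $N$ of $R$ such
that $M\otimes N$ has finite length and
$$\grade M=g,\qquad\dim M=p-g,\qquad\pd M=\dim N=p .$$
In particular {\rm(DI)} and {\rm(SI)} are false. If $p=g+1$, then $M$ can be
chosen cyclic.
\end{theorem}

\begin{proof}
Apply Proposition \ref{EXAMPLE} with $e=p-g$ and $t=1$. The ring $R$ has
dimension and depth $p$. Furthermore $Z=\{\mm\}$, so $\Supp M=W$. The ring
$N=R/PR$ is regular of dimension $p$, and $W\cap V(P)=\{\mm\}$. Finally
$\pd M\ge p$ by Theorem \ref{KNOWN},(c).
\end{proof}

Larger values of $t$ give a complete answer to the problem behind (GC).

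\begin{theorem}\label{GC}
For integers $g,e,d\ge0$ the following are equivalent:
\begin{enumerate}
\item[\rm(1)] there are a noetherian local ring $R$ and a module $M\ne0$ of
finite projective dimension with $\grade M=g$, $\dim M=e$ and $\dim R=d$;
\item[\rm(2)] either $d=g+e$, or $g\ge2$ and $g+e<d\le g+2e$.
\end{enumerate}
In particular {\rm(GC)} is false. The ring in {\rm(1)} can be chosen as a
reduced $k$-algebra, and for $e=1$ the module can be chosen cyclic.
\end{theorem}

\begin{proof}
(1)$\Rightarrow$(2): By (\ref{basic}) we have $g+e\le d$, and equality holds
for $g\le1$ by Theorem \ref{KNOWN},(d). Let $y_1,\dots,y_e$ be a system of
parameters of $M$. Theorem \ref{KNOWN},(c), the Auslander-Buchsbaum formula
and (\ref{basic}) give
$$d-e\le\dim R/(y_1,\dots,y_e)\le\pd M\le\depth R\le g+e .$$

(2)$\Rightarrow$(1): The case $d=g+e$ is realized by cyclic modules over
regular rings. Otherwise $e\ge1$, and we apply Proposition \ref{EXAMPLE} with
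$t=d-g-e+1$. Then $\dim R=n+t=d$. Since $\dim Z=t-1\le e=\dim W$, we get
$\dim M=e$.
\end{proof}

\begin{remarks}
(a) The ring $R_{2,1}$ has dimension $3$. It contains an ideal $J$ of height
$2$ with $\pd R/J=3$ which becomes primary to the maximal ideal in a regular
residue class ring of dimension $3$. The ring $R_{2,2}$ has dimension $4$. It
contains an ideal $J$ with $\pd R/J=3$, $\grade J=2$ and $\dim R/J=1$. By
Theorem \ref{KNOWN},(c),(d) and Theorem \ref{GC} there are no counterexamples
in smaller dimension.

(b) Our rings are graded, and the sets $W$ are linear spaces. Nevertheless
the modules cannot be graded, by [PS2]. The proof forgets the grading in
Remark \ref{SECTION}: if $f$ is a form of degree $\delta$, then the graded
class of $G/fG$ is $[G]-[G(-\delta)]$, which need not vanish.
\end{remarks}

We turn to complete intersections. Part (a) of the next theorem is known (see
[H] for $c=1$, and [D]). We include the short argument, since (b) shows that
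it gives the exact bound.

\begin{theorem}\label{CI}
Let $c\ge1$.
\begin{enumerate}
\item[\rm(a)] Let $R$ be the residue class ring of a regular local ring $Q$
containing a field by a regular sequence of length $c$. If $M,N\ne0$ are
$R$-modules, $\pd M<\infty$ and $M\otimes N$ has finite length, then
$\dim M+\dim N\le\dim R+c-1$.
\item[\rm(b)] For every $n\ge\max(c,2)$ there is such a ring of dimension
$2n-1$, containing $k$, over which equality occurs. If $n\ge c+2$, it can be
chosen as a normal domain.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Write $\chi^R(M,N)=\sum(-1)^i\ell(\Tor^R_i(M,N))$. The module
$\Tor_i^Q(R,N)$ is a direct sum of $\binom ci$ copies of $N$. So the change of
rings spectral sequence gives
$$\chi^Q(M,N)=\sum_i(-1)^i\binom ci\chi^R(M,N)=0 .$$
By Serre's theorem [S] this forces $\dim M+\dim N<\dim Q$.

(b) Let $Q=k[a_1,\dots,a_n,y_1,\dots,y_{n+c-1}]$ and $R=Q/(q_1,\dots,q_c)$,
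where
$$q_i=a_1y_i+a_2y_{i+1}+\dots+a_ny_{i+n-1}.$$
The coefficient matrix of $q_1,\dots,q_c$ with respect to the $y_j$ has rank
$c$ wherever some $a_j$ does not vanish. So outside $V(a)$ the zero scheme of
the $q_i$ is a vector bundle of rank $n-1$ over $\mathbb A^n\setminus\{0\}$.
It is regular of dimension $2n-1$ there. Since $\dim V(a)=n+c-1\le2n-1$, the
$q_i$ form a regular sequence. If $n\ge c+2$, then $R$ is normal by Serre's
criterion.

The module $G=R/(y)$ has dimension $n$, and its support meets $V(a)$ only in
$\mm$. Thus $\pd G_\qq<\infty$ for $\qq\ne\mm$. By Remark \ref{SECTION} and
Corollary \ref{CM},(a) there is a module $M$ of finite projective dimension
with the same support as $G/a_nG$. For $N=R/(a)$ the tensor product has finite
length, and
$$\dim M+\dim N=(n-1)+(n+c-1)=\dim R+c-1 .\qedhere$$
\end{proof}

\begin{remark}
(DI) fails even over a factorial Gorenstein ring with an isolated
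singularity. Let $R$ be the cone over the Grassmannian of planes in $k^5$,
with Pl\"ucker coordinates $z_{ij}$. It has dimension $7$. The closed sets
$$\Gamma=V(z_{15},\dots,z_{45}),\qquad V=V(z_{ij}:\ i<j\le4)$$
have dimensions $5$ and $4$, and they meet only in $\mm$. By Corollary
\ref{CM},(c) the set $\Gamma$ contains the support of a module of finite
projective dimension and of dimension $4$.
\end{remark}

\section{Intersection Multiplicities}

In this section {\it both modules $M$ and $M'$ have finite projective
dimension, and $M\otimes M'$ has finite length.} We write
$$\chi(L,M')=\sum_i(-1)^i\ell(\Tor_i^R(L,M'))$$
for any module $L$ such that $L\otimes M'$ has finite length. This number is
additive in $L$.

Over a regular ring containing a field, $\chi(M,M')$ is zero if
$\dim M+\dim M'<\dim R$, and positive if $\dim M+\dim M'=\dim R$ (see [S]). The example
of [DHM] shows that this does not extend to singular rings when only one
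module has finite projective dimension. When both have, vanishing holds over
complete intersections ([R1], [GS]) and if the singular locus has dimension
at most one [R1].

\begin{theorem}\label{PAIRS}
For every $d\ge4$ there are modules $M,M'$ as above over the normal
Cohen-Macaulay domain $A_{d-1}$ of dimension $d$ such that
$$\dim M=\dim M'=d-2,\qquad\chi(M,M')=0 .$$
So positivity fails for $d=4$, and the dimension inequality fails for
$d\ge5$.
\end{theorem}

\begin{proof}
Put $n=d-1$, $R=A_n$, $G=R/(v)$ and $G'=R/(u)$. The supports of $G$ and $G'$
have dimension $n$ and meet only in $\mm$. We apply Corollary \ref{CM},(a) to
$L=G/u_nG$ and $L'=G'/v_nG'$. It gives modules $M$ and $M'$ of finite
projective dimension which map onto $L$ and $L'$ with kernels of finite
length.

Since $G\otimes M'$ has finite length,
$\chi(L,M')=\chi(G,M')-\chi(G,M')=0$. Moreover $\chi(k,M')=0$, because the
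alternating sum of the Betti numbers of the torsion module $M'$ is zero.
Hence $\chi(M,M')=0$.
\end{proof}

For the last theorem we need a result of Foxby [F]. He shows that for
$\dim L\le1$ the number $\chi(L,M')$ depends on $M'$ only through its MacRae
invariant. This invariant is the unit ideal if $\grade M'\ge2$. So
\begin{equation}\label{foxby}
\chi(L,M')=0\qquad\text{if }\dim L\le1\text{ and }\grade M'\ge2 .
\end{equation}

\begin{theorem}\label{VANISHING}
There are a reduced local $k$-algebra $R$ of dimension $5$ and modules $M,M'$
as above such that
$$\dim M=\dim M'=2,\qquad\chi(M,M')=1 .$$
\end{theorem}

\begin{proof}
Let $R$ be the ring of Proposition \ref{GLUE} for $A=A_3$,
$P=(u_2,u_3,v_2,v_3)$ and $t=3$. Then $\depth R\ge3$ and $\dim R=5$, and
$B=R/PR$ is regular of dimension $5$. Put
\begin{align*}
G&=R/(w,\ u_1,\ v_1),& L&=G/u_3G,\\
G'&=R/(w,\ u_1+u_2,\ v_1+v_2),& L'&=G'/v_3G' .
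\end{align*}
Both $G$ and $G'$ are isomorphic to the domain $A_2$ of dimension $3$, and
their supports meet $V(P)$ only in $\mm$. So at any other point of their
supports $R$ is regular, and they are locally defined by one equation. It
follows that $L$ and $L'$ have dimension $2$, and have projective dimension
$2$ at every point $\qq\ne\mm$ of their supports. Thus they satisfy the
hypotheses of Theorem \ref{MAIN} for every regular sequence of length $3$.

The set $\Supp G\cap\Supp L'$ is the line $V(\qq)$, where
$\qq=(w,u_1,u_2,v_1,v_2,v_3)$. In particular $\Supp L\cap\Supp L'=\{\mm\}$. By
prime avoidance we choose a regular sequence of length $3$ whose zero set $Z$
satisfies
$$Z\cap\Supp L'=\{\mm\},\qquad\dim\big(Z\cap V(w)\big)=1 .$$
Then we choose a second one whose zero set $Z'$ satisfies
$$Z'\cap(Z\cup\Supp G)=\{\mm\}.$$
Both $Z$ and $Z'$ have dimension $2$. Theorem \ref{MAIN} gives surjections
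$M\to L$ and $M'\to L'$ from modules of finite projective dimension, with
kernels $T$ and $T'$ supported in $Z$ and $Z'$. Then $\dim M=\dim M'=2$, the
module $M\otimes M'$ has finite length, and $\grade M'\ge2$. We compute the
two terms of
$$\chi(M,M')=\chi(T,M')+\chi(L,M').$$

For the first it suffices to consider $R/\pp$ with $\pp\in Z$. If
$\pp\not\supset P$, then $\pp\in V(w)$. So $\dim R/\pp\le1$, and
$\chi(R/\pp,M')=0$ by (\ref{foxby}). If $\pp\supset P$, then
$$\chi(R/\pp,M')=\sum_i(-1)^i\chi^B\big(R/\pp,\Tor_i^R(B,M')\big).$$
All modules on the right have dimension at most $2$, and $B$ is regular of
dimension $5$. So every term vanishes by [S]. Hence $\chi(T,M')=0$.

For the second term put $H_i=\Tor^R_i(G,M')$. These modules are supported in
$V(\qq)$, and $R/\qq$ is a discrete valuation ring with parameter $u_3$. The
long exact sequence for $0\to G\overset{u_3}{\to}G\to L\to0$ gives
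$$\chi(L,M')=\sum_i(-1)^i\big(\ell(H_i/u_3H_i)-\ell(0:_{H_i}u_3)\big)
=\sum_i(-1)^i\ell\big((H_i)_\qq\big).$$
The ring $R_\qq$ is regular with parameters $u_1,u_2,v_3$. Since
$\qq\notin Z'$, we have
$$G_\qq=R_\qq/(u_1),\qquad M'_\qq=L'_\qq=R_\qq/(u_1+u_2,\ v_3).$$
So $(H_0)_\qq$ has length $1$, and $(H_i)_\qq=0$ for $i>0$. Therefore
$\chi(M,M')=1$.
\end{proof}

\begin{remark}
The singular locus of the last ring is $V(P)\cap V(w)$, which has dimension
$2$. So the hypothesis on the singular locus in the vanishing theorem of [R1]
cannot be weakened. The ring is not equidimensional. We do not know whether
vanishing can fail for two modules of finite projective dimension over a
Cohen-Macaulay ring, nor whether $\chi(M,M')$ can be negative.
\end{remark}

\begin{thebibliography}{DHM}

\bibitem[BV]{BV} W. Bruns and U. Vetter. {\em Determinantal rings}. Lect.
Notes Math. {\bf 1327}, Springer 1988.

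\bibitem[D]{D} H. Dao. {\em Asymptotic behavior of Tor over complete
intersections and applications}. Preprint, arXiv:0710.5818.

\bibitem[DHM]{DHM} S. P. Dutta, M. Hochster, and J. E. McLaughlin. {\em
Modules of finite projective dimension with negative intersection
multiplicities}. Invent. Math. {\bf 79} (1985), 253--291.

\bibitem[F]{F} H.-B. Foxby. {\em The MacRae invariant}. Commutative Algebra:
Durham 1981, London Math. Soc. Lect. Note Ser. {\bf 72}, Cambridge Univ. Press
1982, 121--128.

\bibitem[FH]{FH} H.-B. Foxby and E. B. Halvorsen. {\em Grothendieck groups for
categories of complexes}. J. K-Theory {\bf 3} (2009), 165--203.

\bibitem[GS]{GS} H. Gillet and C. Soul\'e. {\em Intersection theory using
Adams operations}. Invent. Math. {\bf 90} (1987), 243--277.

\bibitem[H]{H} M. Hochster. {\em The dimension of an intersection in an
ambient hypersurface}. Algebraic Geometry (Chicago 1980), Lect. Notes Math.
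{\bf 862}, Springer 1981, 93--106.

\bibitem[IV]{IV} B. Ichim and U. Vetter. {\em Koszul bicomplexes and
generalized Koszul complexes in projective dimension one}.
arXiv:math/0510598.

\bibitem[L]{L} M. Levine. {\em Localization on singular varieties}. Invent.
Math. {\bf 91} (1988), 423--464.

\bibitem[M]{M} R. E. MacRae. {\em On an application of the Fitting
invariants}. J. Algebra {\bf 2} (1965), 153--169.

\bibitem[PS1]{PS1} C. Peskine and L. Szpiro. {\em Dimension projective finie
et cohomologie locale}. Publ. Math. IH\'ES {\bf 42} (1973), 47--119.

\bibitem[PS2]{PS2} C. Peskine and L. Szpiro. {\em Syzygies et
multiplicit\'es}. C. R. Acad. Sci. Paris S\'er. A {\bf 278} (1974),
1421--1424.

\bibitem[R1]{R1} P. Roberts. {\em The vanishing of intersection multiplicities
of perfect complexes}. Bull. Amer. Math. Soc. {\bf 13} (1985), 127--130.

\bibitem[R2]{R2} P. Roberts. {\em Le th\'eor\`eme d'intersection}. C. R. Acad.
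Sci. Paris S\'er. I {\bf 304} (1987), 177--180.

\bibitem[R3]{R3} P. Roberts. {\em The homological conjectures}. Progress in
Commutative Algebra 1, de Gruyter 2012, 199--230.

\bibitem[RS]{RS} P. Roberts and V. Srinivas. {\em Modules of finite length and
finite projective dimension}. Invent. Math. {\bf 151} (2003), 1--27.

\bibitem[S]{S} J.-P. Serre. {\em Local Algebra}. Springer 2000.

\bibitem[TT]{TT} R. W. Thomason and T. Trobaugh. {\em Higher algebraic
$K$-theory of schemes and of derived categories}. The Grothendieck
Festschrift III, Birkh\"auser 1990, 247--435.

\end{thebibliography}
\end{document}
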